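\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ppb}{\overline{\mathfrak{p}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\rH}{{\rm H}}
\newcommand{\tH}{\widetilde{\rm H}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Hom}{{\rm Hom}}

\begin{document}

\title[Exceptional zeros and $p$-adic heights in anticyclotomic towers]{Exceptional zeros and the non-vanishing of $p$-adic heights in anticyclotomic towers}
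\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $E/\bQ$ be an elliptic curve of analytic rank one with split multiplicative reduction at an odd prime $p$. We prove that the cyclotomic $p$-adic height pairing is non-degenerate at all but finitely many characters of the anticyclotomic $\bZ_p$-extension of $K$, for every imaginary quadratic field $K$ in which $p$ splits and for which $L(E^K,1)\neq 0$, with at most two exceptions. The same holds for newforms of weight two. The exceptional zero at $p$ reduces the question to the value of a fixed binary quadratic form on a line that moves with $K$.

Generic non-vanishing was proved for elliptic curves with complex multiplication by Rubin, and for CM abelian varieties by Burungale--Disegni. Our curves have no complex multiplication, and we do not assume that the $p$-adic height on $E(\bQ)$ is nonzero.
\end{abstract}

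\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Main results}

Schneider \cite{schneider} conjectured that cyclotomic $p$-adic height pairings are non-degenerate. In an anticyclotomic tower where the root number is $-1$, this predicts that the height is nonzero at almost every character, or equivalently that the $\Lambda$-adic height pairing studied in \cite{PR,MR-ICM,howard} is nonzero. Our main result proves this prediction for curves of analytic rank one at primes of split multiplicative reduction, for all but two of the fields over which the analytic rank remains one.

For an imaginary quadratic field $K$, let $K_\infty=\bigcup_nK_n$ be its anticyclotomic $\bZ_p$-extension. Given an elliptic curve $E/\bQ$ and a finite order character $\chi$ of $\Gal(K_\infty/K)$ ramified at the primes above $p$, we write
\[
\langle\;,\;\rangle_\chi:\rH^1_f(K,V_pE(\chi))\times\rH^1_f(K,V_pE(\chi^{-1}))\longrightarrow\bQ_p(\chi)
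\]
for the canonical cyclotomic $p$-adic height pairing between the Bloch--Kato Selmer groups (see \S\ref{subsec:heights}).

\begin{thm}\label{thm:main}
Let $E/\bQ$ be an elliptic curve with split multiplicative reduction at the odd prime $p$, and suppose that $\ord_{s=1}L(E,s)=1$. There is a set $\Sigma(E,p)$ of at most two imaginary quadratic fields with the following property. Let $K\notin\Sigma(E,p)$ be an imaginary quadratic field such that
\begin{itemize}
\item[(i)] $p$ splits in $K$,
\item[(ii)] $L(E^K,1)\neq 0$.
\end{itemize}
Then, for all but finitely many finite order characters $\chi$ of $\Gal(K_\infty/K)$, the space $\rH^1_f(K,V_pE(\chi))$ is one-dimensional and $\langle\;,\;\rangle_\chi$ is non-degenerate.
\end{thm}

Together with the non-triviality of Heegner points, this gives Schneider's conjecture for the new part of the Mordell--Weil group in every sufficiently high layer.

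\begin{cor}\label{cor:MW}
Let $E$, $p$ and $K$ be as in Theorem~\ref{thm:main}, and suppose that every prime dividing the conductor of $E$ splits in $K$. Then for all large $n$ the group
\[
\ker\bigl\{{\rm Tr}:E(K_n)\rightarrow E(K_{n-1})\bigr\}
\]
has rank $p^{n-1}(p-1)$, and the cyclotomic $p$-adic height pairing is non-degenerate on it modulo torsion. For each $E$ and $p$ there are infinitely many such fields $K$.
\end{cor}

\begin{proof}
By Cornut--Vatsal \cite[Thm.~1.10]{CV}, for every large $n$ some character of order $p^n$ occurs in the part of $E(K_n)\otimes\overline{\bQ}_p$ spanned by Heegner points. The representation $E(K_n)\otimes\bQ$ is rational, so all characters of order $p^n$ occur in it. By Theorem~\ref{thm:main}, for large $n$ the Kummer map identifies the corresponding eigenspaces with the lines $\rH^1_f(K,V_pE(\chi))$. The height over $K_n$ is Galois invariant, and it pairs the lines for $\chi$ and $\chi^{-1}$ by $p^n\langle\;,\;\rangle_\chi$ (Proposition~\ref{prop:height}(ii)). This gives the first assertion.

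The splitting condition forces $E^K$ to have root number $+1$, so by Friedberg--Hoffstein \cite[Thm.~B]{FH} condition (ii) holds for infinitely many of the fields satisfying it.
\end{proof}

\begin{rem}
Theorem~\ref{thm:main} falls short of the full conjecture. It says nothing about primes of good or nonsplit multiplicative reduction, or about curves of higher rank over $K$. We expect that $\Sigma(E,p)$ can be taken to be empty, but we cannot prove this in general. We also neither prove nor use the non-degeneracy of the height on $E(\bQ)$.
\end{rem}

Theorem~\ref{thm:main} follows from a formula for the leading term of a two-variable characteristic power series, valid for newforms of weight two. Let $f\in S_2(\Gamma_0(N))$ be a newform with $p\Vert N$ and $a_p(f)=1$. Fix an embedding of its Hecke field into $\overline{\bQ}_p$, let $L$ be the resulting completion, with ring of integers $\cO$, and let $V$ be the self-dual $L$-linear Galois representation attached to $f$. Put
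\[
U:=\rH^1(\bQ_p,L(1))=\widehat{\bQ_p^\times}\otimes_{\bZ_p}L .
\]
We write this plane additively. It has coordinates $\ord_p$ and $\log_p$, where $\log_p(p)=0$, and it contains the Tate period $q$ of $V$ (see \S\ref{subsec:setting}).

An imaginary quadratic field $K$ in which $p=\pp\ppb$ splits determines another vector in $U$. Write $\pp^h=(\pi)$ with $h\geq 1$, regard $K$ as a subfield of $K_\pp=\bQ_p$, and set
\[
w_K:=\tfrac{1}{h}\,[\pi/\overline{\pi}]\in U.
\]

Let $\Gamma=\Gamma^+\times\Gamma^-$ be the Galois group of the $\bZ_p^2$-extension of $K$, decomposed under complex conjugation, and put $\Lambda=\cO[\![\Gamma]\!]$. In \S\ref{subsec:char} we recall the characteristic power series $\cF_K\in\Lambda$ of the Selmer complex of $V$, and we fix generators $s,t$ of the augmentation ideal of $\Lambda[1/p]$ such that $s=0$ is the anticyclotomic line and $t=0$ is the cyclotomic line.

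\begin{thm}\label{thm:leading}
Let $f$ be as above, and suppose that $L(f,\cdot)$ has a simple zero at $1$. There is a nonzero symmetric bilinear form $\cH$ on $U$, depending only on $V$, for which the following holds. Let $K$ be an imaginary quadratic field in which $p$ splits, with quadratic character $\epsilon_K$, and suppose that $L(f\otimes\epsilon_K,1)\neq 0$. Then:
\begin{itemize}
\item[(i)] For some $C\in L^\times$ we have
\[
\cF_K\equiv C\cdot s\cdot\bigl(\log_p(q)\det(\cH)\,s^2-\cH(w_K,w_K)\,t^2\bigr)\pmod{(s,t)^4},
\]
where $\det(\cH)$ is computed in the coordinates $(\ord_p,\log_p)$.
\item[(ii)] If $\cH(w_K,w_K)\neq 0$, then $\cF_K$ vanishes to order exactly one along the anticyclotomic line. Moreover, for all but finitely many finite order characters $\chi$ of $\Gal(K_\infty/K)$, the space $\rH^1_f(K,V(\chi))$ is one-dimensional and $\langle\;,\;\rangle_\chi$ is non-degenerate.
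\item[(iii)] There are at most two fields $K$ with $\cH(w_K,w_K)=0$. There are none if $\det(\cH)=0$, or if $-\det(\cH)$ is not a square in $L$.
\end{itemize}
\end{thm}

\begin{rem}
The form $\cH$ is the cyclotomic height on the extended Selmer group of $V$ over $\bQ$. For an elliptic curve, $\det(\cH)$ is a nonzero multiple of the extended regulator of Mazur--Tate--Teitelbaum \cite{MTT}. Thus if that regulator were to vanish, contrary to expectation, then Theorem~\ref{thm:main} would hold with no exceptional fields. Note also that Theorem~\ref{thm:leading} does not require $\log_p(q)\neq 0$, which is not known for general $f$.
\end{rem}

For elliptic curves the cubic form in part (i) is nonzero even for the exceptional fields. This gives the following result in the direction of Mazur's conjecture on the growth of ranks \cite{mazur-ICM}.

\begin{thm}\label{thm:growth}
Let $E/\bQ$ be an elliptic curve with split multiplicative reduction at the odd prime $p$. Let $K$ be any imaginary quadratic field in which $p$ splits and over which $E$ has analytic rank one. Then $\cF_K$ vanishes to order exactly three at the trivial character, and the corank of ${\rm Sel}_{p^\infty}(E/F)$ is bounded as $F$ runs over the layers of a $\bZ_p$-extension of $K$, except for the anticyclotomic extension and at most two others.
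\end{thm}

The idea of the proof is as follows. At a non-exceptional prime and in rank one, the anticyclotomic universal norms span the line $E(\bQ)\otimes\bQ_p$ for every $K$, and one is left with Schneider's conjecture for $E$. At a split multiplicative prime, the Tate period enlarges this line to a plane, which localization at $p$ identifies with $U$. The height on this plane is nonzero for a local reason, and it does not depend on $K$. The kernel of the anticyclotomic height is the line spanned by $w_K$, and different fields give different lines. At most two of these lines can be isotropic.

\subsection{Relation to previous works}

For elliptic curves with complex multiplication, Bertrand \cite{bertrand} proved that the height of a non-torsion rational point is nonzero. Generic non-vanishing in the anticyclotomic tower of the CM field is due to Rubin, in an appendix to the work of Agboola--Howard \cite{AH}, and it was extended to CM abelian varieties by Burungale--Disegni \cite{BuDi}. For a curve without complex multiplication and a field in which $p$ splits, the earlier cases known to us rest on computing a height in a finite layer, as in Balakrishnan--\c{C}iperiani--Stein \cite{BCS}.

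Exceptional zeros have been a source of non-vanishing before. When the relevant complex $L$-value is nonzero and the extended Selmer group is spanned by the Tate period, the height is essentially $\log_p(q)$, which is nonzero for elliptic curves by \cite{BDGP}. With the formula of Greenberg--Stevens \cite{GS}, this gives generic non-vanishing along Hida families; see Disegni \cite{disegni-univ}. In our setting the weight is fixed, and the height involves a global point.

Extended Mordell--Weil groups and their heights were introduced in \cite{MTT}, and in the anticyclotomic setting by Bertolini--Darmon \cite{BD96}. The dependence of the anticyclotomic $\mathcal{L}$-invariant on $\log_p(\pi/\overline{\pi})$ appears in \cite{BD99,castella}. For elliptic curves, the cubic form in Theorem~\ref{thm:leading}(i) is the extended regulator in Disegni's several-variable $p$-adic Birch and Swinnerton-Dyer formula \cite{disegni-kyoto}, which is the work closest to ours. We use Nekov\'a\v{r}'s theory of Selmer complexes \cite{nekovar} throughout, and the local formula in Proposition~\ref{prop:height}(iii) is well known (see \cite[Ch.~11]{nekovar} and \cite{venerucci}). The question of how the line of universal norms moves with $K$ was raised, for curves of rank two, by Mazur--Rubin \cite{MR-growth}; see also \cite{BCMR}. What we add is that an exceptional zero makes this line move already in rank one, in an explicit way, and that this forces non-vanishing.

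\section{Exceptional zeros for $p$-adic heights}\label{sec:heights}

In this section we compute the discriminant of the height pairing on the extended Selmer group over $K$, for all $\bZ_p$-extensions of $K$ at once. The result is Proposition~\ref{prop:disc}.

\subsection{Setting}\label{subsec:setting}

Let $p$ be an odd prime, and let $f\in S_2(\Gamma_0(N))$ be a newform with $p\Vert N$ and $a_p(f)=1$. Let $\bQ_f$ be its Hecke field and $A/\bQ$ the associated simple abelian variety, so that
\[
V=V_pA\otimes_{\bQ_f\otimes\bQ_p}L.
\]
This is a two-dimensional representation with a perfect alternating pairing $V\times V\rightarrow L(1)$. Since $A$ has split toric reduction at $p$, its $p$-adic uniformization gives an exact sequence of $G_{\bQ_p}$-modules
\begin{equation}\label{eq:fil}
0\rightarrow V^+\rightarrow V\rightarrow V^-\rightarrow 0
\end{equation}
in which $V^-$ is trivial of dimension one. We fix an identification $V^-=L$, and use the pairing to identify $V^+$ with $L(1)$. Let $q\in U=\rH^1(\bQ_p,V^+)$ be the image of $1$ under the connecting map of \eqref{eq:fil}. When $A$ is an elliptic curve, $q$ is a nonzero multiple of the class of its Tate period.

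If $k$ is a finite extension of $\bQ_\ell$, for any prime $\ell$, then $A(k)$ has finite torsion subgroup, and so
\begin{equation}\label{eq:H0}
\rH^0(k,V)=0.
\end{equation}
In particular $q\neq 0$. For $\ell\neq p$ and $\chi$ of finite order, \eqref{eq:H0}, local duality and the local Euler characteristic formula give
\begin{equation}\label{eq:acyclic}
\RG(k,V(\chi))=0.
\end{equation}

\subsection{Selmer complexes and heights}\label{subsec:heights}

Let $F$ be a number field, and let $S$ be a finite set of places of $F$ containing those above $N\infty$. Let $W$ be the twist of $V$, or of a stable lattice in $V$, by a continuous character of $G_{F,S}$. Then $W$ inherits the filtration \eqref{eq:fil} at each $v\mid p$. Put
\[
\RG_f(F,W):={\rm Cone}\Bigl(\RG(G_{F,S},W)\longrightarrow\bigoplus_{v\mid p}\RG(F_v,W^-)\Bigr)[-1],
\]
and write $\tH^i_f(F,W)$ for its cohomology. For $v\mid p$ there are natural maps
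\[
\RG(F_v,W^-)[-1]\overset{j_v}\longrightarrow\RG_f(F,W)\overset{u_v}\longrightarrow\RG(F_v,W^+).
\]
The composite $u_vj_v$ is the connecting map up to sign, and $u_{v'}j_v=0$ for $v'\neq v$.

Now let $\chi$ have finite order, and enlarge $L$ so that it contains the values of $\chi$. By \eqref{eq:acyclic}, the complex $\RG_f(F,V(\chi))$ is independent of $S$, and it is the Selmer complex of \cite{nekovar} with Greenberg's local conditions. By $p$-adic uniformization, the Bloch--Kato condition at $v\mid p$ is the image of $\rH^1(F_v,V^+(\chi))$. Hence there is an exact sequence
\begin{equation}\label{eq:ext}
0\rightarrow\bigoplus_{v\mid p}\rH^0(F_v,L(\chi))\rightarrow\tH^1_f(F,V(\chi))\rightarrow\rH^1_f(F,V(\chi))\rightarrow 0.
\end{equation}
Nekov\'a\v{r}'s duality theorem \cite[Thm.~6.3.4]{nekovar} gives perfect pairings
\begin{equation}\label{eq:duality}
(\;,\;):\tH^i_f(F,V(\chi))\times\tH^{3-i}_f(F,V(\chi^{-1}))\longrightarrow L.
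\end{equation}
With respect to these pairings and local Tate duality, $j_v$ and $u_v$ are adjoint up to sign. By \eqref{eq:H0} and \eqref{eq:duality}, the groups $\tH^i_f(F,V(\chi))$ vanish for $i\neq 1,2$.

Let $\lambda:G_{F,S}\rightarrow\bQ_p$ be a continuous homomorphism. Twisting $V(\chi)$ by the character $1+\varepsilon\lambda$, with values in $L[\varepsilon]/(\varepsilon^2)$, gives an extension of $V(\chi)$ by itself. The associated Bockstein map is
\[
\beta_\lambda:\tH^1_f(F,V(\chi))\longrightarrow\tH^2_f(F,V(\chi)).
\]
Following \cite[\S{11.1}]{nekovar}, the \emph{height pairing} attached to $\lambda$ is
\begin{equation}\label{eq:height}
h_\lambda(a,b):=\pm(\beta_\lambda(a),b),
\end{equation}
with a universal sign that we fix in the proof of Proposition~\ref{prop:height}.

We write $\lambda_v:F_v^\times\rightarrow\bQ_p$ for the local components of $\lambda$ given by class field theory. Let $\kappa:G_\bQ\rightarrow\bQ_p$ be the homomorphism, unramified outside $p$, with $\kappa_p=\log_p$. We use the same letter for its restrictions, and we call $h_\kappa$ the \emph{cyclotomic} height. If $\chi$ is ramified at all $v\mid p$, then the first term of \eqref{eq:ext} vanishes, and $h_\kappa$ is the pairing $\langle\;,\;\rangle_\chi$ of the Introduction.

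Suppose that $\chi=1$ and $F_v=\bQ_p$. We then let $e_v=\pm j_v(1)\in\tH^1_f(F,V)$ be the \emph{exceptional class} at $v$, with the sign chosen so that $u_v(e_v)=q$. We regard $\lambda_v$ as a linear form on $U$.

\begin{prop}\label{prop:height}
The height pairings have the following properties.
\begin{itemize}
\item[(i)] $h_\lambda$ is linear in $\lambda$, and it is symmetric when $\chi=1$.
\item[(ii)] $h_\lambda$ is compatible with automorphisms of $F$, and restriction to a finite extension $F'/F$ multiplies it by $[F':F]$.
\item[(iii)] If $\chi=1$ and $F_v=\bQ_p$, then $h_\lambda(e_v,b)=\lambda_v(u_v(b))$ for all $b\in\tH^1_f(F,V)$.
\end{itemize}
\end{prop}

\begin{proof}
The Bockstein map is given by cup product with $\lambda$, so it is linear in $\lambda$. The symmetry is \cite[Cor.~11.2.2]{nekovar}, which applies because the pairing on $V$ is alternating. The first claim in (ii) holds by transport of structure. The second holds because restriction commutes with Bockstein maps and cup products, and multiplies the sum of the local invariants by the degree.

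For (iii), note that $j_v$ is also defined for the twist of $V$ by $1+\varepsilon\lambda$, so it commutes with the Bockstein maps up to sign. The local Bockstein map $\rH^0(F_v,L)\rightarrow\rH^1(F_v,L)$ sends $1$ to the restriction of $\lambda$. Hence, by adjointness and local class field theory,
\[
(\beta_\lambda(e_v),b)=\pm\bigl(j_v(\lambda\vert_{G_{F_v}}),b\bigr)=\pm\,{\rm inv}_v\bigl(\lambda\vert_{G_{F_v}}\cup u_v(b)\bigr)=\pm\lambda_v(u_v(b)).
\]
The final sign depends only on the conventions for cones, cup products and the reciprocity map. In particular it is independent of $F$, $v$ and $\lambda$, and we take it as the sign in \eqref{eq:height}.
\end{proof}

\subsection{The quadratic form}

From now on we assume that $L(f,\cdot)$ has a simple zero at $1$. By the theorems of Gross--Zagier \cite{GZ} and Kolyvagin--Logach\"ev \cite{KL}, the space $\rH^1_f(\bQ,V)$ is then a line, spanned by the class of a non-torsion point $P\in A(\bQ)$.

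\begin{lem}\label{lem:iso}
The map $u_p:\tH^1_f(\bQ,V)\rightarrow U$ is an isomorphism.
\end{lem}

\begin{proof}
We first note that $P$ has nonzero image in $\rH^1(\bQ_p,V)$. This amounts to $\log_\omega(P)\neq 0$, where $\omega$ is the algebraic eigendifferential on $A$ corresponding to the chosen embedding of $\bQ_f$. It is clear when $A$ is an elliptic curve. In general it is a result of Burungale--Skinner--Wan \cite{BSW}. (If $\log_\omega(P)=0$, the $p$-adic analytic subgroup theorem puts $P$ in a proper algebraic subgroup of $A_{\overline{\bQ}}$. But $\bZ P$ is Zariski dense, because $A$ is simple over $\bQ$.)

By \eqref{eq:ext}, the space $\tH^1_f(\bQ,V)$ has a basis consisting of $e_p$ and a lift $\widetilde{P}$ of $P$. We have $u_p(e_p)=q\neq 0$. The map $U\rightarrow\rH^1(\bQ_p,V)$ kills $q$ and sends $u_p(\widetilde{P})$ to the image of $P$. Hence $u_p(e_p)$ and $u_p(\widetilde{P})$ are linearly independent.
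\end{proof}

We define the symmetric bilinear form $\cH$ on $U$ by
\[
\cH(u_p(a),u_p(b)):=h_\kappa(a,b),\qquad a,b\in\tH^1_f(\bQ,V).
\]
Proposition~\ref{prop:height}(iii) gives
\begin{equation}\label{eq:Hq}
\cH(q,z)=\log_p(z)\qquad\textrm{for all $z\in U$}.
\end{equation}
In particular $\cH\neq 0$.

\subsection{The line attached to an imaginary quadratic field}

Let $K$ be an imaginary quadratic field in which $p=\pp\ppb$ splits, and let $\tau$ be its nontrivial automorphism. Both $K_\pp$ and $K_{\ppb}$ are canonically $\bQ_p$. We regard $K$ as a subfield of $\bQ_p$ through $K_\pp$, so that the image of $\alpha\in K$ in $K_{\ppb}=\bQ_p$ is $\overline{\alpha}$. The vector $w_K$ of the Introduction has $\ord_p(w_K)=1$. Since $\pi\overline{\pi}=p^h$, its other coordinate is $\log_p(w_K)=-c_K$, where
\[
c_K:=\frac{2}{h}\log_p(\overline{\pi}).
\]

\begin{lem}\label{lem:line}\
\begin{itemize}
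\item[(i)] There is a homomorphism $\nu:\Gal(K_\infty/K)\rightarrow\bQ_p$ with
\[
\nu_\pp=-\nu_{\ppb}=\log_p+\,c_K\,\ord_p.
\]
\item[(ii)] We have $c_K\neq 0$, and $c_K\neq c_{K'}$ whenever $K\neq K'$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\nu$ be any nonzero continuous homomorphism $\Gal(K_\infty/K)\rightarrow\bQ_p$. Since $\tau$ acts on it by $-1$, we have $\nu_{\ppb}=-\nu_\pp$. It is unramified outside $p$, and the class group of $K$ is finite, so $\nu_\pp$ is nonzero on $\bZ_p^\times$. After scaling we may assume that $\nu_\pp=\log_p+\,c\,\ord_p$ for some $c\in\bQ_p$. The reciprocity law applied to the $p$-unit $\pi$ gives $\nu_\pp(\pi)+\nu_{\ppb}(\overline{\pi})=0$. Thus $\nu_\pp(w_K)=0$, which says that $c=c_K$.

For (ii), recall that the kernel of $\log_p$ on $\bZ_p^\times$ consists of roots of unity. No positive power of the $p$-adic unit $\overline{\pi}$ is rational, since such a power generates a nontrivial power of $\ppb$. Hence $c_K\neq 0$. Suppose that $c_K=c_{K'}$, and let $\pi',h'$ be the data for $K'$. Then $\overline{\pi}^{\,h'}$ and $(\overline{\pi}')^{h}$ differ by a root of unity in $\bQ_p$, so a positive power of $\overline{\pi}$ lies in $K\cap K'$. This power is not rational, and therefore $K=K'$.
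\end{proof}

\subsection{The discriminant of the height}

Assume now also that $L(f\otimes\epsilon_K,1)\neq 0$. Then $\rH^1_f(\bQ,V(\epsilon_K))=0$ by \cite{KL} or \cite[Thm.~14.2]{kato}. By \eqref{eq:ext}, the space $\tH^1_f(K,V)$ has dimension three. The homomorphisms $\kappa$ and $\nu$ form a basis of $\Hom(\Gamma,\bQ_p)$.

\begin{prop}\label{prop:disc}
There is a basis of $\tH^1_f(K,V)$ in which, for all $x,y\in\bQ_p$,
\[
\det(h_{x\kappa+y\nu})=8x\bigl(\log_p(q)\det(\cH)\,x^2-\cH(w_K,w_K)\,y^2\bigr).
\]
\end{prop}

\begin{proof}
The involution $\tau$ interchanges $e_\pp$ and $e_{\ppb}$, and it acts trivially on $\rH^1_f(K,V)$. Hence its $(-1)$-eigenspace on $\tH^1_f(K,V)$ is spanned by
\[
e^-:=e_\pp-e_{\ppb},
\]
and its $(+1)$-eigenspace is the image of $\tH^1_f(\bQ,V)$ under restriction. By Lemma~\ref{lem:iso}, the latter consists of classes $a_z$, indexed linearly by $z\in U$, with
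\[
u_\pp(a_z)=u_{\ppb}(a_z)=z.
\]

Since $\tau$ fixes the classes $a_z$ and sends $\nu$ to $-\nu$, Proposition~\ref{prop:height}(ii) gives
\[
h_\kappa(a_z,a_{z'})=2\cH(z,z'),\qquad h_\nu(a_z,a_{z'})=0.
\]
We have $u_\pp(e^-)=q$ and $u_{\ppb}(e^-)=-q$. Hence Proposition~\ref{prop:height}(iii) gives, for every $\lambda$,
\[
h_\lambda(e^-,a_z)=\lambda_\pp(z)-\lambda_{\ppb}(z),\qquad h_\lambda(e^-,e^-)=\lambda_\pp(q)+\lambda_{\ppb}(q).
\]
For $\lambda=x\kappa+y\nu$ these two numbers are $2y\,\nu_\pp(z)$ and $2x\log_p(q)$.

Let $z_1,z_2$ be the basis of $U$ dual to $\ord_p,\log_p$, and put $\cH_{ij}=\cH(z_i,z_j)$. By Lemma~\ref{lem:line}(i) and the symmetry of the height, the matrix of $h_{x\kappa+y\nu}$ in the basis $a_{z_1},a_{z_2},e^-$ is
\[
2\begin{pmatrix}
x\cH_{11}&x\cH_{12}&yc_K\\
x\cH_{12}&x\cH_{22}&y\\
yc_K&y&x\log_p(q)
\end{pmatrix}.
\]
Its determinant is
\[
8x^3\log_p(q)\det(\cH)-8xy^2\bigl(\cH_{11}-2c_K\cH_{12}+c_K^2\cH_{22}\bigr).
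\]
Since $w_K=z_1-c_Kz_2$, the expression in parentheses is $\cH(w_K,w_K)$.
\end{proof}

\section{Iwasawa theory}\label{sec:iwasawa}

We keep the hypotheses of Proposition~\ref{prop:disc}. In this section we carry the computation at the trivial character over to almost all characters of a $\bZ_p$-extension.

\subsection{The characteristic power series}\label{subsec:char}

Let $T\subset V$ be a stable lattice, let $\Psi:G_K\rightarrow\Gamma\subset\Lambda^\times$ be the tautological character, and take $S$ to be the set of places above $N\infty$. Put
\[
\mathbf{C}:=\RG_f(K,T\otimes_\cO\Lambda(\Psi)).
\]
The global and local complexes in its definition are perfect over $\Lambda$, and their formation commutes with base change \cite[Prop.~1.6.5]{FK}. The same is therefore true of $\mathbf{C}$. We let $\cF_K\in\Lambda$ be a generator of the characteristic ideal of $\rH^2(\mathbf{C})$, with $\cF_K=0$ if this module is not torsion.

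Fix topological generators $\gamma_\pm$ of $\Gamma^\pm$, and put
\[
s:=\frac{\gamma_+-1}{\kappa(\gamma_+)},\qquad t:=\frac{\gamma_--1}{\nu(\gamma_-)}.
\]
Let $R$ be the localization of $\Lambda[1/p]$ at $(s,t)$. It is a regular local ring with maximal ideal $\mm=(s,t)$ and residue field $L$.

The complex $\mathbf{C}\otimes^{\mathbf{L}}_\Lambda L=\RG_f(K,V)$ has cohomology only in degrees $1$ and $2$, of dimension three in each. Taking a minimal free resolution over $R$, we obtain
\begin{equation}\label{eq:M}
\mathbf{C}_R:=\mathbf{C}\otimes_\Lambda R\simeq\bigl[R^3\overset{M}\longrightarrow R^3\bigr],
\end{equation}
in degrees $1$ and $2$, where $M$ has entries in $\mm$. Put $\Delta:=\det(M)$. Then $\Delta R=\cF_KR$.

\begin{prop}\label{prop:leading}
For some $C\in L^\times$ we have
\[
\Delta\equiv C\cdot s\cdot\bigl(\log_p(q)\det(\cH)\,s^2-\cH(w_K,w_K)\,t^2\bigr)\pmod{\mm^4}.
\]
\end{prop}

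\begin{proof}
Write $M\equiv sM_1+tM_2\pmod{\mm^2}$, where $M_1,M_2$ have entries in $L$. Reducing \eqref{eq:M} modulo $\mm$ identifies both $\tH^1_f(K,V)$ and $\tH^2_f(K,V)$ with $L^3$.

For $\lambda=x\kappa+y\nu$, the character $1+\varepsilon\lambda$ defines a ring homomorphism $R\rightarrow L[\varepsilon]/(\varepsilon^2)$ with $s\mapsto x\varepsilon$ and $t\mapsto y\varepsilon$. Base change of \eqref{eq:M} along this map shows that $\beta_\lambda$ has matrix $xM_1+yM_2$. Since \eqref{eq:duality} is perfect, $\det(xM_1+yM_2)$ is equal to $\det(h_\lambda)$ times a nonzero constant independent of $\lambda$. The result now follows from Proposition~\ref{prop:disc}.
\end{proof}

\subsection{The functional equation}

Let $\sigma$ be the involution of $R$ given by $\gamma_+\mapsto\gamma_+^{-1}$ and $\gamma_-\mapsto\gamma_-$.

\begin{prop}\label{prop:simple}
We have $\sigma(\Delta)R=\Delta R$. If $\cH(w_K,w_K)\neq 0$, then $\Delta=s\Delta'$ with $\Delta'\in R$ and $\Delta'\notin sR$.
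\end{prop}

\begin{proof}
By \cite[Thm.~6.3.4]{nekovar}, the complex $\mathbf{R}\Hom_\Lambda(\mathbf{C},\Lambda)[-3]$ is the Selmer complex of $T^*(1)\otimes_\cO\Lambda(\Psi^{-1})$, formed with the annihilator of $T^+$ at the places above $p$ and with the zero local condition at the other finite places of $S$. After tensoring with $R$ we may replace $T^*(1)$ and its filtration by those of $T$. The local complexes at the places $v\nmid p$ also vanish over $R$, by \eqref{eq:acyclic} and Nakayama's lemma. Hence $\mathbf{R}\Hom_R(\mathbf{C}_R,R)[-3]$ is the base change of $\mathbf{C}_R$ along the involution $\iota:\gamma\mapsto\gamma^{-1}$.

The dual complex is represented in degrees $1$ and $2$ by the transpose of $M$. Comparing the Fitting ideals of $\rH^2$, we get $\iota(\Delta)R=\Delta R$. Since $T$ and its filtration are defined over $\bQ$ and $\bQ_p$ respectively, transport of structure by complex conjugation gives $\tau(\Delta)R=\Delta R$. The first claim follows, because $\sigma=\iota\tau$.

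Suppose that $\cH(w_K,w_K)\neq 0$. Then the cubic form in Proposition~\ref{prop:leading} is nonzero, so $\Delta\neq 0$. Write $\sigma(\Delta)=\eta\Delta$ with $\eta\in R^\times$. Then $\eta\,\sigma(\eta)=1$. Since $\sigma$ acts trivially on the domain $R/sR$, it follows that $\eta\equiv\pm 1\pmod{s}$.

On the other hand, $\sigma(s)\equiv-s\pmod{\mm^2}$ and $\sigma(t)=t$, and the cubic form is odd in $s$. Hence $\eta\equiv-1\pmod{\mm}$, and so $\eta\equiv-1\pmod{s}$. We conclude that $\Delta\equiv\sigma(\Delta)\equiv-\Delta\pmod{s}$, which means that $\Delta=s\Delta'$ for some $\Delta'\in R$. By Proposition~\ref{prop:leading},
\[
\Delta'\equiv-C\,\cH(w_K,w_K)\,t^2\pmod{(s,t^3)},
\]
and therefore $\Delta'\notin sR$.
\end{proof}

\subsection{Specialization}

Since $\mathbf{C}$ is perfect, the isomorphism \eqref{eq:M} is already defined over $\Lambda[1/pg]$ for some $g\in\Lambda$ that does not vanish at the trivial character. If $\chi$ is a finite order character of $\Gamma$ with $\chi(g)\neq 0$, then $\RG_f(K,V(\chi))$ is represented by the matrix $\chi(M)$.

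\begin{prop}\label{prop:spec}\
\begin{itemize}
\item[(i)] Suppose that $\cH(w_K,w_K)\neq 0$. Then for all but finitely many finite order characters $\chi$ of $\Gal(K_\infty/K)$, the map
\[
\beta_\kappa:\tH^1_f(K,V(\chi))\longrightarrow\tH^2_f(K,V(\chi))
\]
is an isomorphism of one-dimensional spaces.
\item[(ii)] Let $\lambda\in\Hom(\Gamma,\bQ_p)$ be such that $h_\lambda$ is non-degenerate on $\tH^1_f(K,V)$. Then $\rH^1_f(K,V(\chi))=0$ for all but finitely many finite order characters $\chi$ of $\Gamma/\ker(\lambda)$.
\end{itemize}
\end{prop}

\begin{proof}
For (i), let $\Delta'$ be as in Proposition~\ref{prop:simple}. Replacing $g$ by a multiple, we may assume that $g\Delta'\in\Lambda$. Both $g$ and $g\Delta'$ have nonzero image in $\Lambda/(\gamma_+-1)=\cO[\![\Gamma^-]\!]$. By the Weierstrass preparation theorem, neither of them vanishes at $\chi$, for all but finitely many $\chi$.

Fix such a $\chi$, and put $B:=L(\chi)[\![X]\!]$. The homomorphism $\Lambda\rightarrow B$ given by
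\[
\gamma_+\mapsto 1+\kappa(\gamma_+)X,\qquad\gamma_-\mapsto\chi(\gamma_-)
\]
extends to $\Lambda[1/pg]$. It sends $s$ to $X$ and $\Delta'$ to a unit. Thus the image of $M$ is a matrix over the discrete valuation ring $B$ whose determinant has valuation one. Its elementary divisors are therefore $1,1,X$, so that
\[
\mathbf{C}\otimes^{\mathbf{L}}_\Lambda B\simeq\bigl[B\overset{X}\longrightarrow B\bigr].
\]
Modulo $X$, this shows that $\tH^1_f(K,V(\chi))$ and $\tH^2_f(K,V(\chi))$ are one-dimensional. Modulo $X^2$, the character $\Psi$ becomes $\chi\cdot(1+X\kappa)$, so $\beta_\kappa$ is the Bockstein map of the complex above. That map is an isomorphism.

For (ii), put $\Lambda_\lambda:=\cO[\![\Gamma/\ker(\lambda)]\!]$ and write $\lambda=x\kappa+y\nu$. The localization of $\Lambda_\lambda[1/p]$ at the augmentation ideal has a uniformizer $X$ such that the images of $s$ and $t$ are $xX$ and $yX$ modulo $X^2$. By Propositions~\ref{prop:disc} and \ref{prop:leading}, the image of $\Delta$ has valuation exactly three, and in particular it is nonzero. The image of $g$ is also nonzero. By Weierstrass preparation again, $\chi(M)$ is defined and invertible for all but finitely many $\chi$. For these characters $\tH^1_f(K,V(\chi))=0$, and we conclude by \eqref{eq:ext}.
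\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{thm:leading}]
The form $\cH$ was defined without reference to $K$, and it is nonzero by \eqref{eq:Hq}. Since $\cF_K$ and $\Delta$ differ by a unit of $R$, part (i) is Proposition~\ref{prop:leading}, and the first claim in part (ii) is Proposition~\ref{prop:simple}.

By Lemma~\ref{lem:line}(i), the inertia groups at $\pp$ and $\ppb$ are open in $\Gal(K_\infty/K)$. Hence all but finitely many finite order characters $\chi$ of this group are ramified at both primes. For these characters \eqref{eq:ext} gives
\[
\tH^1_f(K,V(\chi^{\pm 1}))=\rH^1_f(K,V(\chi^{\pm 1})).
\]
The rest of part (ii) now follows from Proposition~\ref{prop:spec}(i), since \eqref{eq:duality} is perfect.

For part (iii), we have
\[
\cH(w_K,w_K)=\cH_{11}-2c_K\cH_{12}+c_K^2\cH_{22}.
\]
This is the value at $c_K$ of a nonzero polynomial of degree at most two whose coefficients do not depend on $K$. By Lemma~\ref{lem:line}(ii), it vanishes for at most two fields.

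If $-\det(\cH)$ is not a square in $L$, then $\cH$ is anisotropic, so there is no such field. If $\det(\cH)=0$, then $\cH$ has rank one, and \eqref{eq:Hq} forces $\cH(z,z')=a\log_p(z)\log_p(z')$ for some $a\in L^\times$. In that case $\cH(w_K,w_K)=ac_K^2$, which is nonzero by Lemma~\ref{lem:line}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be the newform attached to $E$ by \cite{BCDT}, so that $V=V_pE$ and $a_p(f)=1$. Let $\Sigma(E,p)$ be the set of imaginary quadratic fields $K$ in which $p$ splits and for which $\cH(w_K,w_K)=0$. The result follows from parts (ii) and (iii) of Theorem~\ref{thm:leading}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
The curves $E$ and $E^K$ are isomorphic over $K$, and hence over $\bQ_p$. Interchanging them if necessary, we may assume that $E/\bQ$ has analytic rank one and that $L(E^K,1)\neq 0$.

The Tate period of $E$ is transcendental by \cite{BDGP}, so $\log_p(q)\neq 0$. By Theorem~\ref{thm:leading}(iii), the numbers $\det(\cH)$ and $\cH(w_K,w_K)$ are not both zero. Hence the cubic form
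\[
x\bigl(\log_p(q)\det(\cH)\,x^2-\cH(w_K,w_K)\,y^2\bigr)
\]
is nonzero, and the first assertion follows from Theorem~\ref{thm:leading}(i).

The $\bZ_p$-extensions of $K$ correspond to the points $(x:y)\in\mathbf{P}^1(\bQ_p)$, through the kernel of $x\kappa+y\nu$. The cubic form vanishes at the anticyclotomic point $x=0$ and at no more than two other points. For any of the remaining extensions, Proposition~\ref{prop:disc} shows that Proposition~\ref{prop:spec}(ii) applies. If $F$ is one of its layers, then
\[
{\rm corank}_{\bZ_p}{\rm Sel}_{p^\infty}(E/F)=\dim\rH^1_f(F,V)=\sum_\chi\dim\rH^1_f(K,V(\chi)),
\]
where $\chi$ runs over the characters of $\Gal(F/K)$. Only finitely many characters of the whole tower contribute, so this sum is bounded.
\end{proof}

\end{document}
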